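\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\closes}{\text{ closes}}

\title[Polygons in the hexagonal lattice]{On self-avoiding polygons in the hexagonal lattice: \\ folding, smoothing and closing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p_n$ be the number of length~$n$ self-avoiding polygons in the hexagonal lattice, counted up to translation, and let $\mu=\sqrt{2+\sqrt2}$. Nienhuis predicted that $p_n=n^{-5/2+o(1)}\mu^n$. In $\Z^2$, Hammond obtained an upper bound with exponent $3/2$ on a set of lengths of full density. In the hexagonal lattice, recent preprints of OpenAI give the predicted exponent after summation over lengths. Both results permit large spikes at individual lengths. Taking strip and local mass estimates from those preprints as inputs, we prove that
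\begin{itemize}
\item $p_n\le n^{-5/2+o(1)}\mu^n$ along \emph{all} even $n$;
\item the exponent $5/2$ is attained at $x^{1-o(1)}$ of the lengths $n\le x$;
\item a uniform self-avoiding walk of any odd length $n$ closes with probability at most $n^{-3/2+o(1)}$.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

The number of long self-avoiding polygons is believed to be tied to their spatial size by a hyperscaling relation. One half of this relation is an upper bound on polygon number. A heuristic derivation of that half guides Hammond's study~\cite{Hammond} of polygon counting and of the closing probability. Here we prove it in the hexagonal lattice, with the predicted exponent and with no exceptional lengths. The book~\cite{MS} is a general reference for the subject.

\section{The model}

We use the following coordinates for the hexagonal lattice $\HH$. A point $(x,k)\in\Z^2$ with $x+k$ even is a \emph{gate}. Each gate is the midpoint of a vertical edge whose endpoints are the vertices $(x,k\pm1/3)$. Slanted edges join $(x,k+1/3)$ to $(x\pm1,k+2/3)$. The second coordinate $y$ is called the height. Distances are measured after heights have been multiplied by $\sqrt3$, which makes the hexagons regular. The lattice is preserved by translation from any gate to any other, by reflection in the horizontal or vertical line through a gate, and by rotation through $2\pi/3$ about a vertex.

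Let $c_n$ be the number of $n$-step self-avoiding walks from a given vertex. Write $\W_n$ for the uniform law on these walks and $\Gamma$ for a sample. Duminil-Copin and Smirnov~\cite{DCS} proved that $c_n^{1/n}\to\mu=\sqrt{2+\sqrt2}$.

\begin{definition}
A \emph{polygon} is a simple cycle in $\HH$, considered up to translation. The number of polygons with $n$ edges is denoted by $p_n$. A walk \emph{closes} if its two endpoints are adjacent.
\end{definition}

A polygon of length $n$ has two orientations, and $n/2$ of its vertices are translates of the given one. Thus, for even $n\ge4$,
\begin{equation}\label{e.close}
\W_{n-1}\big(\Gamma\closes\big)=np_n/c_{n-1}\,.
\end{equation}

\section{Main results}

As in \cite{Hammond}, define $\theta_n$ for even $n$ by $p_n=n^{-\theta_n}\mu^n$. Hyperscaling asserts that $\theta_n\to1+d\nu$ in dimension $d$, where $n^\nu$ is the typical diameter at length $n$. In the plane, Nienhuis~\cite{Nienhuis} predicted $\nu=3/4$, and so $\theta_n\to5/2$. Our main result is the following.

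\begin{theorem}\label{t.main}
Let $\eps>0$. For every sufficiently large even $n$,
$$p_n\le n^{-5/2+\eps}\mu^n\,.$$
\end{theorem}

Since $c_n\ge\mu^n$, formula (\ref{e.close}) gives a bound on the closing probability.

\begin{corollary}\label{c.close}
Let $\eps>0$. For every sufficiently large odd $n$,
$$\W_n\big(\Gamma\closes\big)\le n^{-3/2+\eps}\,.$$
\end{corollary}

In $\Z^2$, Madras~\cite{Madras} proved $\theta_n\ge1/2-o(1)$ by joining polygons. Hammond~\cite{Hammond} reached $3/2-o(1)$ on a set of full density, and he observed that his joining inequality cannot exclude spikes in the sequence $p_n\mu^{-n}$. The closing probability in $\Z^d$ was bounded at every length by $n^{-1/4+o(1)}$ in \cite{endpoint}, and by $n^{-1/2+o(1)}$ in \cite{Hammond}. These two results use fluctuations in the numbers of small patterns, which spread length over a window of order $n^{1/2}$.

For the hexagonal lattice, a series of preprints by OpenAI has recently determined several exponents. In particular, by \cite{OAIpolygon},
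\begin{equation}\label{e.tail}
\sum_{P:\,\mathrm{diam}(P)\ge R}\mu^{-|P|}=R^{-2+o(1)}\,,
\end{equation}
where the sum is over polygons and $|P|$ denotes length. That work also relates length to diameter, with the effect that $\sum_{n\ge x}p_n\mu^{-n}=x^{-3/2+o(1)}$. This gives $\theta_n\ge5/2-o(1)$ for most~$n$, but at a prescribed length it gives only $\theta_n\ge3/2-o(1)$. Theorem~\ref{t.main} gains the missing factor of~$n$. To do so, we must spread length over a window of size $n^{1-o(1)}$, and do this even for families of polygons that are polynomially rare.

The exponent in Theorem~\ref{t.main} cannot be improved.

\begin{corollary}\label{c.sharp}
We have $\liminf_{n\in2\N}\theta_n=5/2$. Moreover, for each $\eps>0$, the number of even $n\le x$ with $|\theta_n-5/2|\le\eps$ is $x^{1-o(1)}$.
\end{corollary}

The scope of these results is limited in three ways. First, they rest on estimates from the preprints \cite{OAIstrip,OAImass}, which are stated in Section~\ref{s.inputs} and are not reproved here. (Formula (\ref{e.tail}) is used only for Corollary~\ref{c.sharp}.) Second, we do not prove the matching lower bound at every length, so we do not show that $\theta_n$ converges. Third, we prove nothing about $\Z^d$, where such inputs are unavailable in low dimensions. We also note that the closing exponent is predicted to be $59/32$. The gap of $11/32$ in Corollary~\ref{c.close} comes entirely from the bound $c_n\ge\mu^n$.

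\medskip

\noindent{\bf The structure of the paper.} Part~\ref{p.folding} explains the plan, records the quoted estimates, and proves a non-intersection bound for two bridges by a folding argument. Part~\ref{p.smoothing} proves a local limit upper bound for the displacement and length of a bridge. In Part~\ref{p.together}, the two bounds are combined to prove Theorem~\ref{t.main}.

\part{Non-intersection of bridges via folding}\label{p.folding}

\section{A heuristic prelude and some general tools}

\subsection{Notation}

A quantity is \emph{negligible} in a parameter $n$ if it is $O(n^{-K})$ for every $K$. Positive constants $c$ and $C$ may change from line to line and may depend on any parameters that have been fixed. The growing parameter in a proof is always taken to be sufficiently large.

\subsubsection{Bridges and arches}
Consider a self-avoiding path $\gamma$ that starts at the gate $(0,0)$ and ends at another gate, so that it begins and ends with a half-edge. Write $X(\gamma)$ for its horizontal displacement and $L(\gamma)$ for its number of vertices, which we call its length. Its \emph{weight} is $w(\gamma)=\mu^{-L(\gamma)}$. Polygons are weighted in the same way, and the weight of a set is the sum of the weights of its elements.

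The path is a \emph{bridge} of height $Y(\gamma)=h$ if it ends on the line $y=h$ and otherwise lies strictly between $y=0$ and $y=h$. We admit the empty bridge, of height zero. Let $B_h$ be the weight of the set of bridges of height~$h$. For a bridge $\gamma$, set $Z(\gamma)=(X(\gamma),Y(\gamma),L(\gamma))\in\Z^3$.

The path is an \emph{arch} if it ends on the line $y=0$ and otherwise lies above it. Its height is the least integer $h$ such that it lies below $y=h$.

\subsubsection{Cuts and pieces}
A \emph{cut} of a bridge is an integer $a$ such that the bridge meets the line $y=a$ exactly once. The cuts divide the bridge into irreducible bridges, which we call \emph{pieces}. Bridges thus correspond bijectively to finite sequences of pieces. Under concatenation, $Z$ adds and $w$ multiplies. The set of pieces and their weights are preserved by left-right reflection. They are also preserved by time reversal combined with reflection in a horizontal line. This renewal structure is due to Kesten~\cite{Kesten}.

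\begin{definition}
Two bridges are \emph{compatible} if they have no common vertex other than their first one. The empty bridge is compatible with every bridge. Let $q_k$ be the sum of $w(a)w(b)$ over ordered pairs of compatible bridges $a$ and $b$ having $k$ pieces each.
\end{definition}

\subsection{The plan: the exponent as a sum of three terms}

A bridge of length $n$ should have height about $n^{3/4}$ and about $M=n^{9/16}$ pieces. Cut a polygon of length $n$ at $J$ turning points of its height, which we call tips, so that $J$ bridges result. Split each bridge into a large piece and two strings of pieces, one leading to each of its tips.

A large piece has weight about $M^{-1}$. The two strings at a tip are compatible, so their joint weight is at most $\sum_{k,l\le M}q_{\min(k,l)}$. The next result shows that this is at most $M^{1+o(1)}$. Cutting therefore costs only $n^{o(1)}$ for each tip.

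\begin{proposition}\label{p.fold}
As $k\to\infty$, $q_k\le k^{-1+o(1)}$.
\end{proposition}

The polygon must close horizontally, close vertically, and have length~$n$. If one string has about $M$ pieces, these constraints should cost $n^{-3/4}$, $n^{-3/4}$ and $n^{-1}$. Their product is $n^{-5/2}=M^{-40/9}$.

\begin{proposition}\label{p.llt}
As $k\to\infty$, uniformly in $z\in\Z^3$, the set of bridges with $k$ pieces and with $Z=z$ has weight at most $k^{-40/9+o(1)}$.
\end{proposition}

A spike could still come from polygons all of whose strings are short, since these provide no smoothing. This is why we use many tips rather than two. Each tip with short strings contributes a small negative power of $n$, so such polygons may be ignored when $J$ is a large constant.

\subsection{The estimates that we quote}\label{s.inputs}

Here are the two inputs from preprints, in our notation and in the form in which we use them.

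\begin{theorem}[\cite{OAIstrip}]\label{t.strip}
There are $c,C>0$ such that, for all integers $h\ge1$,
$$ch^{-1/4}\le B_h\le Ch^{-1/4}\qquad\text{and}\qquad ch^{3/4}\le\sum_\gamma|X(\gamma)|\,w(\gamma)\le Ch^{3/4}\,,$$
where the sum is over arches of height at most $h$.
\end{theorem}

\begin{theorem}[\cite{OAImass}]\label{t.mass}
Let $\eta>0$. The following holds outside an event of negligible $\W_n$-probability. For every vertex $v$ of $\Gamma$ and every $s\in[1,n^{1/2}]$, the number of vertices of $\Gamma$ within distance $s$ of $v$ lies between $n^{-\eta}s^{4/3}$ and $n^{\eta}s^{4/3}$.
\end{theorem}

We also use three older facts.

\begin{proposition}\label{p.old}
There is $C>0$ such that, for all $n,h\ge1$:
\begin{enumerate}
\item $\mu^n\le c_n\le e^{C\sqrt n}\mu^n$;
\item the set of arches of height greater than $h$ has weight at most $CB_h$;
\item $\sum_\beta2^{t(\beta)}w(\beta)\le C$, where the sum is over bridges of height $h$ and $t(\beta)$ counts the vertices of $\beta$ at height $h-1/3$.
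\end{enumerate}
\end{proposition}

Part (1) is submultiplicativity together with the Hammersley--Welsh bound~\cite{HW}; see \cite{DGHM} for $\HH$. Part (2) follows from the identity $\cos(3\pi/8)A_h+B_h=1$ of \cite{DCS,BBDDG}, in which $A_h$ is the weight of arches of height at most $h$. Part (3) follows from the version of this identity with a surface fugacity in \cite{BBDDG}, because $2<1+\sqrt2$.

\subsection{Renewal estimates}

For $s\in(0,1)$, factorization into pieces gives
$$\sum_{h\ge0}B_hs^h=\sum_{j\ge0}\Big(\sum_{\text{pieces }\pi}w(\pi)s^{Y(\pi)}\Big)^j\,.$$
By Theorem~\ref{t.strip}, the left-hand side is of order $(1-s)^{-3/4}$. Letting $s\to1$, we recover Kesten's relation: $w$ is a probability measure on pieces. We use $\PP$ and $\E$ for independent samples from it, and write $Z=(X,Y,L)$ for the data of one sample. In particular, $q_k$ is a probability. Taking $s=e^{-1/u}$ yields
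\begin{equation}\label{e.trunc}
\E\min(1,Y/u)\le Cu^{-3/4}\qquad\text{for }u\ge1\,.
\end{equation}
An \emph{infinite bridge} is the concatenation of an infinite sequence of independent pieces. It has a cut at $h$ with probability $B_h$.

\begin{lemma}\label{l.count}
Let $\eta>0$. Except with probability negligible in $u$, an infinite bridge has at most $u^{3/4+\eta}$ cuts in $[0,u]$, and two independent infinite bridges have at most $u^{1/2+\eta}$ common cuts there.
\end{lemma}

\noindent{\bf Proof.} Each count $V$ is the number of points in $[0,u]$ of a renewal process started at zero. Hence $\PP(V>i+j)\le\PP(V>i)\PP(V>j)$. By Markov's inequality, $\PP(V>t\,\E V)\le2^{-\lfloor t/3\rfloor}$. The two means are $\sum_{h\le u}B_h\le Cu^{3/4}$ and $\sum_{h\le u}B_h^2\le Cu^{1/2}$. \qed

\section{Fold points are few: deriving Proposition~\ref{p.fold}}

The number $kq_k$ is essentially the mean number of cuts at which a bridge can be folded back without meeting itself. We will show that a bridge with many such cuts can be folded at several pairs of them at once. This produces so many other bridges that the original must be rare.

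Several earlier ideas enter. Our move reverses the unfolding of a zigzag used by Duminil-Copin and Hammond~\cite{subballistic}. The counting is a multi-valued map argument of the kind used for global join plaquettes in \cite{Hammond}. The planar order of the two branches at a turning point was exploited by Lu~\cite{Lu}, whose estimate uses common cuts. The point specific to our argument is that two folds of the same handedness can always be performed together.

\subsection{Right folds and typical bridges}

Fix $\eps\in(0,1/10)$, and set $\delta=\eps/10$ and $U=k^{4/3-\eps}$. Let $\omega$ be the concatenation of $3k$ independent pieces, and let $h_0<\dots<h_{3k}$ be its cuts.

For $k\le i\le2k$, consider two bridges that start at the cut $h_i$. One consists of the next $k$ pieces. The other is the mirror image in $y=h_i$ of the previous $k$ pieces, read backwards. We call $h_i$ a \emph{right fold} if these bridges are compatible and the former leaves its first vertex by the right-hand slanted edge. By symmetry, this has probability $q_k/2$.

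Call $\omega$ \emph{typical} if
\begin{enumerate}
\item[(a)] its height is at most $k^{10}$;
\item[(b)] any $k$ consecutive pieces have total height at least $U$;
\item[(c)] its cuts can be covered by at most $k^\eps$ intervals of length $U$;
\item[(d)] no piece has more than $k^\delta$ vertices of maximal height.
\end{enumerate}

\begin{lemma}\label{l.typical}
The bridge $\omega$ is typical with probability at least $1-k^{-2}$.
\end{lemma}

\noindent{\bf Proof.} By (\ref{e.trunc}), (a) fails with probability at most $3k\,\E\min(1,Y/k^{10})\le Ck^{-6}$. Since $U^{3/4}=k^{1-3\eps/4}$, Lemma~\ref{l.count} shows that (b) fails with negligible probability. A greedy covering of the cuts uses at most $1+\sum_i\min(1,Y_i/U)$ intervals, where $Y_i=h_i-h_{i-1}$. The summands are independent and lie in $[0,1]$, and their sum has mean at most $Ck^{3\eps/4}$. Chernoff's bound thus handles (c). Finally, by Proposition~\ref{p.old}(3), the probability that (a) holds and (d) fails is at most $Ck^{11}2^{-k^\delta}$. \qed

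\subsection{Folding at two cuts}

Let $\omega$ be typical. Let $a^-<a<b<b^+$ be right folds in an interval of length $U$. Set $s=b-a$, and suppose that
\begin{equation}\label{e.room}
a-a^->s\qquad\text{and}\qquad b^+-b>s\,.
\end{equation}
We define three paths:
\begin{itemize}
\item $\omega^1$ is the part of $\omega$ between the cuts $a^-$ and $a$;
\item $\omega^2$ is the mirror image in $y=a$ of the part between $a$ and $b$;
\item $\omega^3$ is the part between $b$ and $b^+$, lowered by $2s$.
\end{itemize}
At each of the two junctions, consecutive paths share a half-edge and a vertex. Concatenate the paths and erase these two half-edges. The two shared vertices are called the upper and lower \emph{tips}.

\begin{lemma}\label{l.twofold}
The resulting path is a translate of a bridge of height $b^+-a^--2s$.
\end{lemma}

\noindent{\bf Proof.} By (\ref{e.room}), the path lies between the heights of its ends. It remains to check self-avoidance. The path $\omega^2$ crosses the strip $\Sigma=\{a-s\le y\le a\}$ and divides it into a left and a right part. Since $\omega^1\subseteq\{y\le a\}$ and $\omega^3\subseteq\{y\ge a-s\}$, it is enough to show that, away from the junctions, $\omega^1\cap\Sigma$ lies in the left part and $\omega^3\cap\Sigma$ in the right part.

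Let $F$ be the mirror image in $y=a$ of the $k$ pieces that follow $a$. By (b), $F$ crosses a horizontal strip that contains $\omega^1$. Since $a^-$ is a right fold, $\omega^1$ is contained in the $k$ pieces that precede $a$. Compatibility at $a$ then shows that $\omega^1$ meets $F$ only at the upper tip and in the half-edge above it. The path $F$ leaves this tip downwards and to the right, so $\omega^1$ reaches it from the lower left. The rest of $\omega^1$ is connected and avoids $F$, and hence lies to the left of $F$.

Because $b$ is a cut within $k$ pieces of $a$, we have $F\cap\Sigma=\omega^2$. The right part of $\Sigma$ is therefore connected, disjoint from $F$, and unbounded to the right. It lies to the right of $F$, and so does not meet $\omega^1$.

The same argument at $b$, with time, height and handedness reversed, places $\omega^3\cap\Sigma$ in the right part. \qed

Such double folds may be made simultaneously in several disjoint intervals $[a^-,b^+]$, since each replaces one factor of $\omega$ by another bridge.

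\subsection{Many right folds give many choices}

Fix an integer $J\ge50/\eps$, and set $T=\lceil k^\delta\rceil$. A \emph{cell} is an interval $[iT^j,(i+1)T^j)$ with $i,j$ non-negative integers. If $j\ge1$, its \emph{children} are the $T$ cells of length $T^{j-1}$ inside it.

\begin{lemma}\label{l.select}
Suppose that $\omega$ is typical and has more than $k^{2\eps}$ right folds. Then there are a cell, of length $Tu$ say, and $J$ \emph{blocks} inside it, as follows. A block consists of right folds $a^-,a^\circ,b^+$ and two sets $\mathcal R,\mathcal R'$ of at least $k^{\eps/2}$ right folds each. The intervals $[a^-,b^+]$ of different blocks are disjoint and have length at most $U$. For any $a\in\mathcal R$ and $b\in\mathcal R'$, the quantity $s=b-a$ satisfies (\ref{e.room}) and
\begin{equation}\label{e.marker}
a-s+2u<a^\circ<a-2u\,.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} By (c), some interval of length $U$ contains a set $S$ of at least $k^\eps$ right folds. Call a cell \emph{rich} if it contains at least $k^{\eps/2}$ points of $S$.

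We claim that some cell has at least $(\log k)^3$ rich children. If not, any cell with $m\ge k^{3\eps/4}$ points of $S$ has a child with at least
$$\frac{m-Tk^{\eps/2}}{(\log k)^3}\ge\frac{m}{2(\log k)^3}$$
such points. Start from the least cell containing $[0,k^{10}]$ and apply this at most $10/\delta+1$ times. We reach a cell of length one with $k^{\eps-o(1)}$ points of $S$, which is impossible.

Take a cell as in the claim, let $u$ be the length of its children, and number the children in order. Divide the indices of the rich children into $J$ consecutive groups, each of size at least $c(\log k)^3$. Let $i_0$ and $i_4$ be the least and greatest indices in one group. We will find $i_1<i_2<i_3$ in the group such that
\begin{equation}\label{e.indices}
i_2-i_1\ge3,\quad i_3-i_2\ge i_2-i_1+4,\quad\min(i_2-i_0,i_4-i_3)\ge i_3-i_2+2\,.
\end{equation}
The integers strictly between $i_0$ and $i_4$ can be covered by $C\log k$ intervals, each of length at most half its distance to $\{i_0,i_4\}$. One of these contains a subset $I$ of the group of size at least $c(\log k)^2$. The last inequality in (\ref{e.indices}) holds for all $i_2<i_3$ in $I$.

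Set $i_3=\max I$, and list every third element of $I$ as $j_1<j_2<\cdots$. If $(i_1,i_2)=(j_t,j_{t+1})$ violates the middle inequality, then $i_3-j_{t+1}<(i_3-j_t)/2+2$. This can hold for only $C\log k$ successive values of $t$. Some pair therefore satisfies (\ref{e.indices}).

Choose $a^-,a^\circ,b^+\in S$ in the children numbered $i_0,i_1,i_4$. Let $\mathcal R$ and $\mathcal R'$ be the parts of $S$ in the children $i_2$ and $i_3$. The distance between points of children $i<i'$ lies strictly between $(i'-i-1)u$ and $(i'-i+1)u$. Thus (\ref{e.indices}) implies (\ref{e.room}) and (\ref{e.marker}). \qed

\subsection{The folds can be located}

\noindent{\bf Proof of Proposition~\ref{p.fold}.} Let $\Omega$ be the set of typical $\omega$ with more than $k^{2\eps}$ right folds. For each $\omega\in\Omega$, fix a cell and blocks as in Lemma~\ref{l.select}. Choose $(a,b)\in\mathcal R\times\mathcal R'$ in every block and make the $J$ double folds. There are at least $k^{\eps J}$ choices. Each yields a bridge $\chi$ of height at most $k^{10}$. Since $\chi$ is shorter than $\omega$, we have $w(\chi)\ge w(\omega)$.

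We now bound the number of ways in which a given $\chi$ can arise. Its $2J$ tips determine $\omega$ and the choices, by unfolding, so it is enough to locate the tips. First specify the cell, in at most $Ck^{10}$ ways.

Consider one block. Let $\tilde a$ and $\tilde a^\circ$ be the heights to which $a$ and $a^\circ$ are lowered by the folds in earlier blocks. Let $g$ be the greatest multiple of $u$ strictly below $\tilde a^\circ$. By (\ref{e.marker}),
$$\tilde a-s<g<\tilde a^\circ<g+2u<\tilde a\,.$$
The folded blocks all lie above the bottom of the first block. Hence $g$ lies in the cell, and can be specified in at most $T$ ways.

Let $\tau$ be the first time that $\chi$ has height $g$ after it has had height $g+2u$. The latter height is first reached on $\omega^1$. That path cannot then return to height $g$, because $a^\circ$ is a cut of $\omega$. The path $\omega^2$ does descend to height $g$. So $\tau$ occurs on $\omega^2$.

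It follows that the upper tip is a highest vertex of $\chi$ before $\tau$, and the lower tip is a lowest vertex after $\tau$. The highest vertices before $\tau$, up to and including the upper tip, come from the single piece of $\omega$ that ends at~$a$. The lowest vertices after $\tau$, up to and including the lower tip, are images of highest vertices of the piece that ends at $b$. By (d), each tip is determined by $\tau$ and by a rank that is at most $k^\delta$.

Thus $\chi$ arises in at most $Ck^{10}(Tk^{2\delta})^J$ ways. Summing weights,
$$k^{\eps J}\,\PP(\Omega)\le Ck^{10+3\delta J}\sum_{h\le k^{10}}B_h\le Ck^{20+3\delta J}\,.$$
Our choices of $\delta$ and $J$ give $\PP(\Omega)\le k^{-2}$. By Lemma~\ref{l.typical}, the mean number of right folds, which is $(k+1)q_k/2$, is then at most $k^{2\eps}+1$. As $\eps$ may be taken arbitrarily small, the proof is complete. \qed

We will use the proposition in the form
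\begin{equation}\label{e.Q}
Q_m:=\sum_{i=0}^mq_i\le m^{o(1)}\,.
\end{equation}

\part{Smoothing by irreducible pieces}\label{p.smoothing}

To prove Proposition~\ref{p.llt}, we need to know that, at every scale $u$, pieces of total weight $u^{-3/4+o(1)}$ move each coordinate of $Z$ by the expected amount. Section~\ref{s.regular} transfers Theorem~\ref{t.mass} to bridges, polygons and arches. Section~\ref{s.llt} passes from arches to single pieces by means of (\ref{e.Q}), and concludes with a Fourier estimate.

\section{Regular bridges, polygons and arches}\label{s.regular}

\subsection{Inserting a bridge into a walk}

\begin{lemma}\label{l.bridge}
Let $\eta>0$. Let $\mathcal B$ be the set of bridges $\beta$ of length at most $m$ such that either
\begin{enumerate}
\item $L(\beta)<m^{-\eta}Y(\beta)^{4/3}$; or
\item for some $s\in[1,m]$, more than $m^\eta s^{4/3}$ vertices of $\beta$ lie within distance $s$ of one of its vertices.
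\end{enumerate}
Then $w(\mathcal B)$ is negligible in $m$.
\end{lemma}

\noindent{\bf Proof.} Let $\bar c(n)=\max\{c_k\mu^{-k}:m^3\le k\le n\}$. By Proposition~\ref{p.old}(1), $1\le\bar c(n)\le e^{Cm^{3/2}}$ for $m^3\le n\le3m^3$. This function cannot double $m^2$ times in that range. So there is $n\ge m^3$ with $n+m+2\le3m^3$ and $\bar c(n+m+2)\le2\bar c(n)$. Let $k$ attain the maximum in $\bar c(n)$.

Take a $k$-step walk and a highest vertex $v$ of it. If the vertical edge at $v$ points downwards, then $v$ is an endpoint. In that case, extend the walk upwards by one step and call the new endpoint $v$. Now follow the walk to $v$, continue to the gate above $v$, and follow a translate of some $\beta\in\mathcal B$. Finish with a half-edge and the upside-down image of the part of the walk from $v$ onwards. The three parts occupy disjoint ranges of heights. We thus obtain a self-avoiding walk with $k'\in[k,k+m+2]$ steps. Up to translation, a given walk arises in at most $Cm^6$ ways.

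The new walk violates the conclusion of Theorem~\ref{t.mass} with $\eta/4$ in place of $\eta$. In case (2), this is immediate. In case (1), $Y(\beta)\ge m^{3\eta/4}$, and a disc of radius $Y(\beta)/4$ about a vertex near the middle height of $\beta$ contains only vertices of $\beta$. Hence, for any $K$,
$$c_k\mu^{-k}\,w(\mathcal B)\le Cm^6\sum_{k'=k}^{k+m+2}m^{-K}c_{k'}\mu^{-k'}\le Cm^{7-K}c_k\mu^{-k}\,.$$
\qed

\subsection{Polygons}

\begin{definition}
A polygon of length $n$ is \emph{$\eta$-regular} if its diameter is at most $n^{3/4+\eta}$ and every disc of radius $s\ge1$ contains at most $n^\eta s^{4/3}$ of its vertices.
\end{definition}

\begin{lemma}\label{l.regular}
Let $\eta>0$. The polygons of length $n$ that are not $\eta$-regular have negligible weight. The heights on an $\eta$-regular polygon of length $n$ range over an interval of length at least $cn^{3/4-6\eta}$.
\end{lemma}

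\noindent{\bf Proof.} Cut the polygon at a highest and a lowest vertex, and add outward half-edges to the two resulting paths. We obtain two bridges of length at most $n$. They determine the polygon, whose weight is $\mu^2$ times the product of theirs. The set of all bridges of length at most $n$ has weight at most $Cn$. So, outside a set of negligible weight, neither bridge lies in the set $\mathcal B$ of Lemma~\ref{l.bridge} with parameters $n$ and $\eta/2$.

The bound on discs follows, and the height range is at most $n^{3/4+3\eta/8}$. The latter bound also holds after rotation through $2\pi/3$, and this bounds the diameter.

A regular polygon with height range $h$ is covered by $Cn^{3/4+\eta}/h$ discs of radius $2h$. Therefore $n\le Cn^{3/4+2\eta}h^{1/3}$, which is the second claim. \qed

\subsection{Arches}

\begin{lemma}\label{l.arch}
Let $\eta\in(0,1/2)$. Let $\mathcal A_N$ be the set of arches with height in $(N^{1-\eta},N]$, with $|X|\ge N^{1-\eta}$, with diameter at most $N^{1+\eta}$, and with length at most $N^{4/3+\eta}$. Then $w(\mathcal A_N)\ge cN^{-1/4-\eta}$ for large $N$.
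\end{lemma}

\noindent{\bf Proof.} By Theorem~\ref{t.strip}, the sum of $|X|w$ over arches of height at most $N$ is at least $cN^{3/4}$. We show that arches outside $\mathcal A_N$ contribute $o(N^{3/4})$. This suffices, because $|X|\le N^{1+\eta}$ on $\mathcal A_N$.

Arches of height at most $N^{1-\eta}$ contribute at most $CN^{3(1-\eta)/4}$, by the same theorem. By Proposition~\ref{p.old}(2), so do higher arches with $|X|<N^{1-\eta}$.

Any remaining arch outside $\mathcal A_N$ has length $\ell\ge N^{1-\eta}$. Either $\ell>N^{4/3+\eta}$, or else $\ell\le N^{4/3+\eta}$ and its diameter exceeds $N^{1+\eta}$. Let $a(\ell,x)$ be the weight of such arches with length $\ell$ and with $X=x$. Take two of them and reflect one in $y=0$. Together they form a polygon of length $2\ell$, and each polygon arises at most $2\ell$ times.

In the first case, this polygon has height range at most $2\ell^{3/(4+3\eta)}$. In the second, it has diameter at least $\ell^{(3+3\eta)/(4+3\eta)}$. In neither case is it $\eta'$-regular, if $\eta'>0$ is small enough. By Lemma~\ref{l.regular}, $a(\ell,x)^2$ is negligible in $\ell$, uniformly in $x$ and $N$. The sum of $|x|\,a(\ell,x)$ over $|x|\le\ell$ and $\ell\ge N^{1-\eta}$ is therefore negligible in $N$. \qed

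\section{The local limit bound: deriving Proposition~\ref{p.llt}}\label{s.llt}

\subsection{From arches to pieces}

\begin{lemma}\label{l.scales}
Let $\delta>0$. For all large $u$,
\begin{enumerate}
\item $\E\big[X^2;\,|X|\le u^{1+\delta}\big]\ge u^{5/4-\delta}$;
\item $\PP\big(u^{1-\delta}\le Y\le u\,,\ u^{4/3-\delta}\le L\le u^{4/3+\delta}\big)\ge u^{-3/4-\delta}$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} We may assume $\delta<1$. Set $N=\lfloor u\rfloor$ and $\eta=\delta/40$. Call a piece \emph{tame} if $Y\le N$, $|X|\le N^{1+\eta}$ and $L\le N^{4/3+\eta}$.

Cut an arch $\gamma\in\mathcal A_N$ at its first highest vertex. Read both parts from the gate above that vertex, and turn them upside down. We obtain compatible bridges $a$ and $b$ that determine $\gamma$. They have equal height, all their pieces are tame, and
$$w(a)w(b)=\mu^{-1}w(\gamma)\,,\qquad|X(a)-X(b)|\ge N^{1-\eta}\,.$$
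Let $\alpha=(\alpha_1,\alpha_2,\dots)$ and $\beta=(\beta_1,\beta_2,\dots)$ be the pieces of two independent infinite bridges. Let $\mathcal E$ be the event that they begin with the pieces of such a pair $(a,b)$. Each common cut accounts for at most one pair. Hence $\mu^{-1}w(\mathcal A_N)\le\E[V;\mathcal E]$, where $V$ is the number of common cuts in $[0,N]$. Lemmas~\ref{l.count} and~\ref{l.arch} give
\begin{equation}\label{e.event}
\PP(\mathcal E)\ge cN^{-3/4-2\eta}\,.
\end{equation}

Let $G_i$ be the event that the first $i$ pieces of $\alpha$ and of $\beta$ form compatible bridges, so that $\PP(G_i)=q_i$. For $f\in\{X,Y\}$, define
$$S^f_j=\sum_{i=1}^j\mathbf 1_{G_{i-1}}\,\mathbf 1_{\alpha_i\text{ is tame}}\,f(\alpha_i)\,.$$
Suppose that $\mathcal E$ occurs with the pair $(a,b)$, and that $a$ has $j$ pieces. Then $j\le N$. Also, $G_i$ occurs for all $i\le j$, because the part of $\beta$ that follows $b$ lies above $a$. Thus $S^f_j=f(a)$. The same holds with the roles of $\alpha$ and $\beta$ exchanged.

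By left-right symmetry, $S^X$ is a martingale, and $\E(S^X_N)^2\le Q_N\,\E[X^2;\text{tame}]$. One of $|X(a)|$ and $|X(b)|$ is at least $N^{1-\eta}/2$. Kolmogorov's maximal inequality therefore gives
$$\PP(\mathcal E)\le8N^{-2+2\eta}\,Q_N\,\E[X^2;\text{tame}]\,.$$
By (\ref{e.Q}) and (\ref{e.event}), $\E[X^2;\text{tame}]\ge cN^{5/4-5\eta}$. This proves (1).

Markov's inequality for $S^Y_N$ gives $\PP(\mathcal E)\le N^{-1+\eta}Q_N\,\E[Y;\text{tame}]$. Hence $\E[Y;\text{tame}]\ge cN^{1/4-4\eta}$. By (\ref{e.trunc}), pieces with $Y\le N^{1-20\eta}$ contribute at most $CN^{1/4-5\eta}$ to this mean. So tame pieces with $Y>N^{1-20\eta}$ have probability at least $cN^{-3/4-4\eta}$. Those among them with $L<N^{4/3-30\eta}$ have negligible weight, by Lemma~\ref{l.bridge}(1) with $m=N^2$. This proves (2). \qed

\subsection{The characteristic function}

The remaining step is a concentration estimate in the manner of Esseen~\cite{Esseen}. For $t\in[-\pi,\pi]^3$, let $\phi(t)=\E e^{it\cdot Z}$. For $t\ne0$, define $r=r(t)$ by
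$$r^{-1}=\max\big(|t_1|,\,|t_2|,\,|t_3|^{3/4}\big)\,.$$

\begin{lemma}\label{l.char}
As $t\to0$, $1-|\phi(t)|^2\ge r^{-3/4-o(1)}$.
\end{lemma}

\noindent{\bf Proof.} Let $\|\cdot\|$ denote distance to $2\pi\Z$, and set $\Phi=\E\|t\cdot Z\|^2$. With $Z'$ an independent copy of $Z$, we have $1-|\phi(t)|^2\ge c\,\E\|t\cdot(Z-Z')\|^2$. Restricting $Z'$ to one of its atoms gives $1-|\phi(t)|^2\ge c\Phi-Cr^{-2}$. It is thus enough to bound $\Phi$ from below. Since $(X,Y,L)$ and $(-X,Y,L)$ have the same law,
$$4\Phi\ge\max\Big(\E\|2t_1X\|^2,\ \E\|2t_2Y+2t_3L\|^2\Big)\,.$$
Fix a small $\eps>0$. We apply Lemma~\ref{l.scales} with $\delta=\eps/100$, in three cases.

Suppose first that $|t_1|=r^{-1}$. Take $u=r^{1-\eps}$. When $|X|\le u^{1+\delta}$, we have $\|2t_1X\|=2|X|/r$. Part (1) of the lemma gives $\Phi\ge r^{-2}u^{5/4-\delta}\ge r^{-3/4-2\eps}$.

Suppose next that $|t_2|\ge r^{-1-\eps/2}$. Take $u=r^{1-3\eps}$. On the event in part~(2),
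$$r^{-7\eps/2-\delta}\le|t_2|Y\le r^{-3\eps}\qquad\text{and}\qquad|t_3|L\le r^{-4\eps+\delta}\,.$$

In the remaining case, $|t_3|=r^{-4/3}$ and $|t_2|<r^{-1-\eps/2}$. Take $u=r^{1-\eps}$. On the event in part (2),
$$r^{-4\eps/3-\delta}\le|t_3|L\le r^{-4\eps/3+\delta}\qquad\text{and}\qquad|t_2|Y\le r^{-3\eps/2}\,.$$

In each of the last two cases, one term dominates the other and both tend to zero. Hence $\|2t_2Y+2t_3L\|\ge r^{-4\eps}$ on an event of probability at least $r^{-3/4-\delta}$. So $\Phi\ge r^{-3/4-9\eps}$ in all cases. \qed

\medskip

\noindent{\bf Proof of Proposition~\ref{p.llt}.} By Fourier inversion, the weight in question is at most $\int|\phi(t)|^k\,dt$, the integral being over the torus. The set $\{|\phi|=1\}$ is a closed subgroup of the torus, and $|\phi|$ is invariant under translation by it. By Lemma~\ref{l.char}, zero is isolated in this subgroup, which is therefore finite. Up to a constant factor and an exponentially small error, we may integrate over a fixed small neighbourhood of zero.

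Let $\eps>0$. By Lemma~\ref{l.char}, the part of this neighbourhood where $r(t)\le k^{4/3-\eps}$ contributes a negligible amount. The set $\{r(t)>R\}$ has volume $8R^{-10/3}$. The other part thus contributes at most $8k^{-40/9+10\eps/3}$. \qed

\part{Folding and smoothing combined}\label{p.together}

\section{Cutting a polygon at many tips}

\begin{lemma}\label{l.tips}
Let $J\ge4$ be even, let $\eta\in(0,1/10)$, and set $\rho=n^{3/4-7\eta}$. Let $P$ be an $\eta$-regular polygon of large length $n$. After a possible rotation through $2\pi/3$, there are vertices $v_1,\dots,v_J$ in cyclic order on $P$ such that, with indices taken modulo $J$,
\begin{enumerate}
\item $(-1)^j\big(y(v_j)-y(v_{j\pm1})\big)\ge\rho$ for every $j$;
\item on the path from $v_{j-1}$ to $v_{j+1}$ through $v_j$, the vertex $v_j$ is a highest one if $j$ is even, and a lowest one if $j$ is odd.
\end{enumerate}
\end{lemma}

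\noindent{\bf Proof.} Let $y'$ denote height after the rotation. Divide $P$ into successive arcs, ending each one as soon as $y$ or $y'$ differs by at least $2\rho$ from its starting value. An incomplete arc may be left over. Each arc has diameter at most $C\rho$, and so has at most $Cn^\eta\rho^{4/3}$ vertices. There are therefore at least $cn^{25\eta/3}$ complete arcs. After rotating if necessary, $y$ changes by at least $2\rho$ along at least half of them.

Set $m=\lceil n^{8\eta}\rceil+2$. Since $25/3>8$, we can form $J$ consecutive groups of $2m$ such arcs. In each group, $y$ moves in the same direction along $m$ of the arcs, say upwards. Between some two consecutive ones among these, $y$ must fall by at least $\rho$. Otherwise their starting heights would span more than $(m-1)\rho>n^{3/4+\eta}$. The stretch of $P$ spanned by each group thus contains both a rise and a fall of size at least $\rho$.

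Select a rise in the $j$th stretch for even $j$, and a fall for odd $j$. Between the end of the $j$th selected path and the start of the next, take a highest vertex for even $j$ and a lowest one for odd $j$. These vertices satisfy (1).

Among cyclically ordered $J$-tuples that satisfy (1), choose one that maximizes $\sum_j(-1)^jy(v_j)$. It satisfies (2), since otherwise we could move one vertex and increase the sum. \qed

We call the $v_j$ the \emph{tips} of $P$. The two neighbours of a tip on $P$ are both below it or both above it, so its vertical edge is unused and points outwards. Extend the path from $v_j$ to $v_{j+1}$ by a half-edge at each end, and turn it upside down if it descends. By (2), the result is a bridge, which we call the $j$th \emph{leg}. The lengths of the legs sum to $n+J$. The two legs that meet at a tip are compatible when both are read from that tip.

\section{Proving Theorem~\ref{t.main} and Corollary~\ref{c.sharp}}

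\noindent{\bf Proof of Theorem~\ref{t.main}.} Fix $\eps\in(0,1/10)$ and an even integer $J\ge4/\eps$. Set
$$\eta=\frac{\eps}{8J}\,,\qquad\rho=n^{3/4-7\eta}\,,\qquad M=n^{9/16+\eta}\,.$$
We will show that $p_n\mu^{-n}\le Cn^{-5/2+6\eps}$, which suffices because $\eps$ is arbitrary.

\medskip

\noindent{\bf Step one: discarding negligible sets.} By Lemmas~\ref{l.regular} and~\ref{l.tips}, up to a factor of two and a negligible error, we need only consider regular polygons that have tips without being rotated. Fix a choice of tips for each of them.

Each leg has height at most $R=\lceil2n^{3/4+\eta}\rceil$. The set of bridges of height at most $R$ has weight at most $CR$. The weight of those with more than $M$ pieces is at most $R$ times the probability that an infinite bridge has more than $M$ cuts in $[0,R]$. This is negligible, by Lemma~\ref{l.count}. Since the legs determine the polygon, we may also assume that every leg has at most $M$ pieces. Let $\mathcal P$ be the set of polygons that remain.

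\medskip

\noindent{\bf Step two: decoupling the tips.} We remove one piece from each leg. (Lu~\cite{Lu} also decouples successive turning points by splitting the branches between them, using a different rule.) A leg has height at least $\rho$, so its pieces $\pi$ satisfy
$$\sum_\pi\min\big(1,Y(\pi)/\rho\big)\ge1\,.$$
We may therefore sum over the choice of one piece $\pi_j$ in the $j$th leg, with this factor attached. The rest of the leg consists of a bridge $b_j$ read from $v_j$ and a bridge $a_{j+1}$ read from $v_{j+1}$. We call these bridges strings; they may be empty. The strings and the pieces $\pi_j$ determine the polygon. Hence
\begin{equation}\label{e.chain}
w(\mathcal P)\le\mu^J\sum\ \prod_{j=1}^Jw(\pi_j)\min\big(1,Y(\pi_j)/\rho\big)\,w(a_j)\,w(b_j)\,.
\end{equation}
The sum is over pieces $\pi_j$ and compatible pairs $(a_j,b_j)$ of bridges with at most $M$ pieces each, subject to
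\begin{equation}\label{e.constraints}
\begin{gathered}
\sum_j\big(X(b_j)+X(\pi_j)-X(a_{j+1})\big)=0\,,\\
\sum_j(-1)^j\big(Y(b_j)+Y(\pi_j)+Y(a_{j+1})\big)=0\,,\\
\sum_j\big(L(b_j)+L(\pi_j)+L(a_{j+1})\big)=n+J\,.
\end{gathered}
\end{equation}
When $a_j$ and $b_j$ have $k$ and $l$ pieces, we enlarge the sum by asking only that their first $\lfloor\min(k,l)/2\rfloor$ pieces form compatible bridges.

Suppose for a moment that (\ref{e.constraints}) is ignored, and that each string has at most $m$ pieces, where $1\le m\le M$. The sum then factorizes over $j$. By (\ref{e.trunc}) and (\ref{e.Q}), each factor is at most
\begin{equation}\label{e.factor}
C\rho^{-3/4}\sum_{k,l\le m}q_{\lfloor\min(k,l)/2\rfloor}\le C\rho^{-3/4}\,m\,Q_n\le n^{8\eta}\,\frac mM\,.
\end{equation}

\medskip

\noindent{\bf Step three: short strings and long strings.} Consider first the terms of (\ref{e.chain}) in which every string has at most $Mn^{-\eps}$ pieces. For these we ignore (\ref{e.constraints}). By (\ref{e.factor}), they contribute at most
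$$\mu^Jn^{(8\eta-\eps)J}\le\mu^Jn^{\eps-4}\,.$$

In any other term, some string has $k>Mn^{-\eps}$ pieces. Specify such a string, in one of $2J$ ways, and specify the number of pieces in every string. The last $\lceil k/2\rceil$ pieces of the chosen string do not enter the relaxed compatibility condition. Once all other pieces are given, (\ref{e.constraints}) prescribes the sum of $Z$ over these last pieces. By Proposition~\ref{p.llt}, summing over them gives a factor of at most
$$\big(Mn^{-\eps}/2\big)^{-40/9+\eta}\le n^{-5/2+5\eps}\,.$$
The sum over everything else is bounded by (\ref{e.factor}) with $m=M$. These terms thus contribute at most
$$2J\mu^J\,n^{-5/2+5\eps}\,n^{8\eta J}=2J\mu^J\,n^{-5/2+6\eps}\,.$$
Adding the two contributions completes the proof. \qed

\medskip

\noindent{\bf Proof of Corollary~\ref{c.sharp}.} Let $\eta>0$. By Lemma~\ref{l.regular}, the polygons with diameter greater than $x^{3/4+\eta}$ and length less than $x$ have weight negligible in $x$. Thus (\ref{e.tail}) gives
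$$\sum_{n\ge x}p_n\mu^{-n}\ge x^{-3/2-o(1)}\,.$$
Fix $\eps,\delta>0$. By Theorem~\ref{t.main}, the terms with $n>x^{1+\delta}$ sum to at most $x^{-3/2-\delta}$. The terms with $\theta_n>5/2+\eps$ sum to at most $Cx^{-3/2-\eps}$. The other terms therefore sum to at least $x^{-3/2-o(1)}$. By Theorem~\ref{t.main} again, each of them is at most $x^{-5/2+o(1)}$ and has $\theta_n\ge5/2-\eps$. So at least $x^{1-o(1)}$ even integers $n\le x^{1+\delta}$ satisfy $|\theta_n-5/2|\le\eps$. As $\delta$ is arbitrary, this proves the second assertion. The first follows from it and from Theorem~\ref{t.main}. \qed

\end{document}
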